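\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand\Mcal{{\mathcal M}}
\newcommand\Ecal{{\mathcal E}}
\newcommand\Dcal{{\mathcal D}}
\newcommand\Zcal{{\mathcal Z}}
\newcommand\Wcal{{\mathcal W}}
\newcommand\BH{{\mathcal B(\mathcal H)}}
\newcommand\Reals{{\mathbf R}}
\newcommand\Ints{{\mathbf Z}}
\newcommand\Complex{{\mathbf C}}
\newcommand\Ex{{\mathbb E}}
\newcommand\eps{\varepsilon}
\newcommand\la{\lambda}
\newcommand\sgn{\operatorname{sgn}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}

\begin{document}

\title[Weak type estimates]{Higher order weak type estimates}
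\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Taylor remainder of order $n$ of an operator function lies in the weak trace class when the perturbation is in the Schatten $n$-class and the $n$th derivative of the function is bounded. The case $n=1$ is the Nazarov--Peller conjecture, proved by Caspers, Potapov, Sukochev and Zanin. For $n\geq2$, the estimate was known for generalized absolute values and related functions. We deduce it from a H\"ormander--Mikhlin theorem for multilinear Schur multipliers. The linear case of that theorem gives the weak type $(1,1)$ endpoint of the multiplier theorem of Conde-Alonso, Gonz\'alez-P\'erez, Parcet and Tablate. All estimates hold in arbitrary semi-finite von Neumann algebras.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Mcal$ be a von Neumann algebra with a normal faithful semi-finite trace $\tau$. Given a self-adjoint operator $H_0$ affiliated with $\Mcal$, an element $V=V^*\in\Mcal$, and a sufficiently regular function $f$, put
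\[
R_{n,H_0,V}(f)=f(H_0+V)-\sum_{j=0}^{n-1}\frac1{j!}\frac{d^j}{dt^j}\bigg|_{t=0}f(H_0+tV).
\]
For numbers, this remainder is at most $\norm{f^{(n)}}_\infty|V|^n/n!$ in absolute value. We ask how much of this bound survives for operators. Let $\Wcal_n$ be the class of functions $f(t)=\int_\Reals e^{ist}\,d\nu_f(s)$ with $\int(1+|s|)^n\,d|\nu_f|(s)<\infty$. The following is known.

\begin{thm}[see \cite{PS,PSS}]
Let $\Mcal=\BH$, $f\in\Wcal_n$ and $1<r<\infty$. Then
\begin{align}
\norm{R_{n,H_0,V}(f)}_r&\leq c_{n,r}\,\|f^{(n)}\|_\infty\norm{V}_{nr}^n,\label{eq:strong}\\
|\tau[R_{n,H_0,V}(f)]|&\leq c_n\,\|f^{(n)}\|_\infty\norm{V}_n^n,\label{eq:trace}
\end{align}
whenever the right-hand sides are finite.
\end{thm}

The estimate \eqref{eq:trace} underlies the existence of higher order spectral shift functions. It goes back to Krein for $n=1$ and to Koplienko for $n=2$. Dykema and Skripka \cite{DS} proved it for all $n$ with $\norm V_2$ in place of $\norm V_n$. The trace in \eqref{eq:trace} cannot be replaced by the trace norm; see \cite{Davies} for $n=1$ and \cite{CLPST} for $n=2$. The natural substitute for \eqref{eq:strong} at $r=1$ is the weak type estimate
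\begin{equation}\label{eq:weak}
\norm{R_{n,H_0,V}(f)}_{1,\infty}\leq c_n\,\|f^{(n)}\|_\infty\norm V_n^n .
\end{equation}
In $\BH$, it says that the $k$th singular value of the remainder is $O(1/k)$.

For $n=1$, the estimate \eqref{eq:weak} was conjectured by Nazarov and Peller \cite{NP} and proved in \cite{CPSZ}. For $n\geq2$, the remainder is a multiple operator integral whose symbol is the divided difference $f^{[n]}$. Caspers, Sukochev and Zanin \cite{CSZ} proved a weak type estimate for this integral when $f(t)=t^{n-1}|t|$, and for $C^{n+1}$ functions that agree with it outside $[-1,1]$. The case of a general $f$ was left open. Caspers and Reimann \cite{CR1,CR2} showed that the bound in the Schatten $r$-class grows like $(r-1)^{-1}$ as $r\to1$. By extrapolation, this controls the sum of the first $k$ singular values by $\log k$, which is weaker than \eqref{eq:weak}.

A related endpoint problem arises already for linear maps. Let $S_\phi$ be the Schur multiplier that multiplies the kernel of an operator on $L^2(\Reals^d)$ by $\phi(x,y)$. Conde-Alonso, Gonz\'alez-P\'erez, Parcet and Tablate \cite{CGPT} proved that $S_\phi$ is completely bounded on the Schatten $p$-class, $1<p<\infty$, if $\phi$ is of class $C^{[d/2]+1}$ off the diagonal and
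\begin{equation}\label{eq:HMS}
\norm\phi_{\rm HMS}=\max_{|\gamma|\leq[d/2]+1}\ \sup_{x\neq y}\,|x-y|^{|\gamma|}\big(|\partial_x^\gamma\phi(x,y)|+|\partial_y^\gamma\phi(x,y)|\big)<\infty .
\end{equation}
Their endpoint estimate is of BMO type; another proof of the theorem is given in \cite{GPPR}. Weak type $(1,1)$ is known for symbols that can be transferred to Fourier multipliers, by the Calder\'on--Zygmund theory of \cite{Parcet}. This is how $f^{[1]}$ is treated in \cite{CPSZ}. To our knowledge, it has not been established under \eqref{eq:HMS}.

We prove \eqref{eq:weak} for every $n$, and we prove that \eqref{eq:HMS} implies weak type $(1,1)$. Both results follow from one theorem on multilinear Schur multipliers (see section \ref{sec:main}). For divided differences in $\BH$, we also determine all exponents for which the weak type estimate holds.

One ingredient is the spline representation used in \cite{DS}. There, $f^{[n]}$ is written as the integral of $f^{(n)}$ against a basic spline, and the problem of order $n$ is reduced to one of order $n-1$. The spline is then integrated against a multiple spectral measure. This last step needs bounded variation, which, as shown in \cite{DS}, can fail for $V$ in the Schatten $n$-class. We use the spline and the classical recursion for divided differences one scale at a time. They show that each localized piece of $f^{[n]}$ has an absolutely convergent Fourier integral, with a power of the frequency to spare (Lemma \ref{lem:spline}). The pieces are then summed by martingale inequalities, and no measure of bounded variation is needed.

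The martingales come from the block diagonal subalgebras associated with nested partitions of the spectrum. The spare regularity lets us replace each piece of the symbol by step functions. These produce coefficients that are central in the preceding subalgebra, and so commute with the stopping projections. The stopping projections are due to Cuculescu \cite{Cuc}, and Proposition \ref{prop:linear} is a variant of Randrianantoanina's theorem on martingale transforms \cite{Rand} (see also \cite{PR,CCP}). Shifted grids, expansions into operators of growing complexity, and separation of scales are familiar from the dyadic theory of singular integrals; see \cite{Hyt} and, for the multilinear noncommutative case, \cite{DLMV}.

Sections \ref{sec:dd}--\ref{sec:mart} contain the tools. The main results are stated in section \ref{sec:main} and proved in sections \ref{sec:general} and \ref{sec:rem}. We write $L_p=L_p(\Mcal,\tau)$, denote by $\mu_t(X)$ the generalized singular values of $X$, and set $\norm X_{1,\infty}=\sup_{t>0}t\mu_t(X)$. The letter $c$ denotes constants that may depend on $n$, $d$ and the exponents involved, but never on $\Mcal$, the operators or the symbol. We make no attempt to optimize them.

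\section{Divided differences and splines}\label{sec:dd}

Let $\Sigma_n=\{u\in[0,1]^{n+1}:\sum_ju_j=1\}$, with Lebesgue measure normalized to have mass $1/n!$. We use the following classical facts (see \cite[Sections 4.7 and 5.2]{DL} and \cite[Section 2]{DS}).

\begin{prop}\label{prop:dd}
Let $f\in C^n(\Reals)$ and $x=(x_0,\dots,x_n)\in\Reals^{n+1}$.
\begin{enumerate}
\item\label{dd:simplex} $f^{[n]}(x)=\int_{\Sigma_n}f^{(n)}(u\cdot x)\,du$. In particular, $f^{[n]}$ is symmetric.
\item\label{dd:rec} For $1\leq j\leq n$,
\[(x_j-x_0)f^{[n]}(x)=f^{[n-1]}(x_1,\dots,x_n)-f^{[n-1]}(x_0,\dots,\widehat{x_j},\dots,x_n).\]
\item\label{dd:spline} If the $x_j$ are not all equal, then $f^{[n]}(x)=\int_\Reals f^{(n)}(t)B_x(t)\,dt$. The basic spline $B_x$ is bounded, is supported in $[\min_jx_j,\max_jx_j]$, and has integral $1/n!$.
\item\label{dd:zero} $(tf(t))^{[n]}(0,x_1,\dots,x_n)=f^{[n-1]}(x_1,\dots,x_n)$.
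\end{enumerate}
\end{prop}

A \emph{symbol} is a complex function of $x=(x_0,\dots,x_n)\in(\Reals^d)^{n+1}$. The \emph{diagonal} is the set where $x_0=\dots=x_n$. For a map $\sigma:\Reals^d\to\Reals^d$, write $\psi^\sigma(x)=\psi(\sigma x_0,\dots,\sigma x_n)$.

\begin{defi}
Let $\norm\psi_\pi$ be the least $C$ such that, for every finite $F\subset\Reals^d$, the restriction of $\psi$ to $F^{n+1}$ is $C$ times a convex combination of products $a_0(x_0)\cdots a_n(x_n)$ with $|a_j|\leq1$. For $0<\alpha\leq1$, put
\[
\norm\psi_{(\alpha)}=\norm\psi_\pi+\sup_\sigma\frac{\norm{\psi-\psi^\sigma}_\pi}{\sup_y|\sigma y-y|^\alpha},
\]
where $\sigma$ runs over all maps with $0<\sup_y|\sigma y-y|<\infty$.
\end{defi}

For fixed $F$, the convex combinations in question form a compact set. Integrals of products are therefore allowed as well.

Put $\rho(x)=\big(\sum_{j=1}^n|x_j-x_0|^2\big)^{1/2}$. Fix $\theta\in C_c^\infty\big((\frac14,\frac34)^d\big)$ and $\chi\in C_c^\infty\big((\frac1{32},\frac14)\big)$ such that
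\[
\sum_{l\in\Ints^d}\theta(y-l/3)=1\quad(y\in\Reals^d),\qquad\sum_{k\in\Ints}\chi(4^{-k}t)=1\quad(t>0),
\]
and let $w(x)=\theta(x_0)\chi(\rho(x))$. This function is smooth, is supported in $(0,1)^{d(n+1)}$, and vanishes near the diagonal. If $x+y$ means that $y\in\Reals^d$ is added to each $x_j$, then
\begin{equation}\label{eq:unity}
\sum_{k\in\Ints}\sum_{l\in\Ints^d}w(4^{-k}x-l/3)=1\quad\text{off the diagonal.}
\end{equation}

\begin{defi}
For a symbol $\phi$, put $\phi_{k,l}(x)=w(x)\,\phi\big(4^k(x+l/3)\big)$ and
\[
[\phi]_\alpha=\sup_y|\phi(y,\dots,y)|+\sup_{k,l}\norm{\phi_{k,l}}_{(\alpha)}.
\]
\end{defi}

If $\psi(x)=\int e^{i\xi\cdot x}\,d\nu(\xi)$, write $\norm\psi_{A_\alpha}=\int(1+|\xi|)^\alpha\,d|\nu|(\xi)$. This norm is submultiplicative and is finite on $C_c^\infty$.

\begin{lemma}\label{lem:wiener}
$\norm\psi_{(\alpha)}\leq(2n+3)\norm\psi_{A_\alpha}$.
\end{lemma}

\begin{proof}
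It suffices to consider $\psi(x)=e^{i\xi\cdot x}$, for which $\norm\psi_\pi=1$. Suppose that $|\sigma y-y|\leq\eps$ for all $y$. Changing one variable at a time, we write $\psi-\psi^\sigma$ as a sum of $n+1$ products. In each product, one factor is bounded by $\min(2,|\xi|\eps)\leq2|\xi|^\alpha\eps^\alpha$ and the others by $1$.
\end{proof}

\begin{lemma}\label{lem:spline}
Let $d=1$ and $f\in C^n(\Reals)$. Then $[f^{[n]}]_{1/4}\leq c\,\|f^{(n)}\|_\infty$.
\end{lemma}

\begin{proof}
On the diagonal, $|f^{[n]}|\leq\|f^{(n)}\|_\infty/n!$. Fix $k,l$ and put $g(t)=4^{-kn}f(4^k(t+l/3))$. Then $(f^{[n]})_{k,l}=wg^{[n]}$ and $\|g^{(n)}\|_\infty=\|f^{(n)}\|_\infty$. Expand
\[
g^{(n)}=\sum_{m\in\Ints}b_mh_m\ \text{ in }L^2[0,1],\qquad h_m(t)=e^{2\pi imt},\qquad\sum_m|b_m|^2\leq\|f^{(n)}\|_\infty^2 .
\]
If $w(x)\neq0$, the spline $B_x$ is bounded and supported in $[0,1]$. Proposition \ref{prop:dd}\,\eqref{dd:spline}, applied to $g$ and to each $h_m$, therefore gives the pointwise identity
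\begin{equation}\label{eq:series}
wg^{[n]}=\frac{b_0}{n!}\,w+\sum_{m\neq0}\frac{b_m}{(2\pi im)^n}\,wh_m^{[n]} .
\end{equation}

We now lower the order. We have $w=\sum_{j=1}^n(x_j-x_0)w_j$, where $w_j=(x_j-x_0)w/\rho^2\in C_c^\infty$. By Proposition \ref{prop:dd}\,\eqref{dd:rec}, the function $wh_m^{[n]}$ is a sum of $2n$ terms of the form $\pm w_jh_m^{[n-1]}$, with $h_m^{[n-1]}$ evaluated at $n$ of the variables. By Proposition \ref{prop:dd}\,\eqref{dd:simplex},
\[
\|h_m^{[n-1]}\|_{A_\alpha}\leq(2\pi|m|)^{n-1}(1+2\pi|m|)^\alpha .
\]
Hence \eqref{eq:series} and the Cauchy--Schwarz inequality give
\[
\|wg^{[n]}\|_{A_{1/4}}\leq c\sum_m|b_m|(1+|m|)^{-3/4}\leq c\,\|f^{(n)}\|_\infty .
\]
Lemma \ref{lem:wiener} completes the proof.
\end{proof}

\begin{lemma}\label{lem:mikhlin}
(i) Let $n=1$, $0<\alpha\leq1$ and $s>d/2+\alpha$. For continuous $\psi$,
\[
\norm\psi_{(\alpha)}\leq c\Big(\sup_x\norm{\psi(x,\cdot)}_{H^s}+\sup_y\norm{\psi(\cdot,y)}_{H^s}\Big).
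\]
In particular, $[\phi]_{1/4}\leq c\norm\phi_{\rm HMS}$ if $\phi$ is taken to be $0$ on the diagonal.\\
(ii) Let $n\geq1$ and $s=[d(n+1)/2]+1$. Suppose that $|\phi|\leq1$, that $\phi$ is of class $C^s$ off the diagonal, and that $|\partial^\gamma\phi|\leq\rho^{-|\gamma|}$ for $|\gamma|\leq s$. Then $[\phi]_{1/4}\leq c$.
\end{lemma}

\begin{proof}
(i) Let $K_y\in H^s(\Reals^d)$ represent evaluation at $y$. Then $\norm{K_y}\leq c$ and
\[
\norm{K_y-K_{y'}}^2=c\int|e^{i\xi\cdot y}-e^{i\xi\cdot y'}|^2(1+|\xi|^2)^{-s}\,d\xi\leq c\,|y-y'|^{2\alpha}.
\]
We have $\psi(x,y)=\langle\psi(x,\cdot),K_y\rangle$ and
\[
\psi(x,y)-\psi(\sigma x,\sigma y)=\langle\psi(x,\cdot),K_y-K_{\sigma y}\rangle+\langle\psi(\cdot,\sigma y),K_x-K_{\sigma x}\rangle .
\]
By Grothendieck's inequality \cite{Pisier}, a symbol $\langle u_x,v_y\rangle$ has $\pi$-norm at most $K_G\sup_x\norm{u_x}\sup_y\norm{v_y}$. This proves the first claim. For the second, take $s=[d/2]+1$. Since $|x-y|\geq1/32$ on the support of $w$, the derivatives of $\phi_{k,l}$ of order at most $s$ in either variable are bounded by $c\norm\phi_{\rm HMS}$.

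(ii) In the same way, the $\phi_{k,l}$ are bounded in $H^s(\Reals^{d(n+1)})$. This space embeds in $A_{1/4}$, so Lemma \ref{lem:wiener} applies.
\end{proof}

\section{Multiple operator integrals and remainders}\label{sec:moi}

We use the following properties of singular values \cite{FK}. One has $\mu_t(X^*)=\mu_t(X)$, $\mu_{s+t}(X+Y)\leq\mu_s(X)+\mu_t(Y)$ and $\mu_t(X)\leq t^{-1/p}\norm X_p$. If $X=Xe$ for a projection $e$ with $\tau(e)\leq t$, then $\mu_t(X)=0$. Finally, $\norm\cdot_{1,\infty}$ is lower semicontinuous for convergence in measure, and hence for convergence in $L_p$ or in the operator norm. Splitting $t$ in proportion to the numbers $\norm{X_i}_{1,\infty}^{1/2}$ gives
\begin{equation}\label{eq:half}
\Big\|\sum_iX_i\Big\|_{1,\infty}^{1/2}\leq\sum_i\norm{X_i}_{1,\infty}^{1/2}
\end{equation}
for finite sums, and therefore for series that converge in measure.

Let $E_0,\dots,E_n$ be finitely supported spectral measures on $\Reals^d$ with values in $\Mcal$. The multilinear Schur multiplier with symbol $\phi$ is the finite sum
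\begin{equation}\label{eq:sum}
T_\phi(V_1,\dots,V_n)=\sum_{x_0,\dots,x_n}\phi(x_0,\dots,x_n)\,E_0(x_0)V_1E_1(x_1)\cdots V_nE_n(x_n),
\end{equation}
where $E_j(y)=E_j(\{y\})$. For $f\in\Wcal_n$ and arbitrary self-adjoint operators $H_0,\dots,H_n$ affiliated with $\Mcal$, put, as in \cite{ACDS},
\begin{multline}\label{eq:moi}
T^{H_0,\dots,H_n}_{f^{[n]}}(V_1,\dots,V_n)\\
=\int_\Reals(is)^n\int_{\Sigma_n}e^{isu_0H_0}V_1e^{isu_1H_1}\cdots V_ne^{isu_nH_n}\,du\,d\nu_f(s).
\end{multline}

\begin{lemma}\label{lem:approx}
Let $f\in\Wcal_n$ and $V_j\in L_{p_j}$, where $1\leq p_j<\infty$ and $1/r=\sum_j1/p_j\leq1$. Then \eqref{eq:moi} converges in $L_r$, and it is a limit in $L_r$ of sums \eqref{eq:sum} with $\phi=f^{[n]}$.
\end{lemma}

\begin{proof}
Multiplication by a bounded $*$-strongly convergent sequence, on either side, converges pointwise on $L_p$ for $p<\infty$. So the integrand is bounded and continuous in $L_r$. Choose Borel functions $\sigma_N$ with finitely many values and $\sigma_N(t)\to t$. If each $H_j$ is replaced by $\sigma_N(H_j)$, then \eqref{eq:moi} becomes a sum \eqref{eq:sum}, by Proposition \ref{prop:dd}\,\eqref{dd:simplex}. Since $e^{is\sigma_N(H_j)}\to e^{isH_j}$ $*$-strongly, dominated convergence applies.
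\end{proof}

\begin{lemma}\label{lem:rem}
Let $V=V^*\in\Mcal$. For $f\in\Wcal_{n-1}$, the remainder is defined and
\begin{equation}\label{eq:crude}
\norm{R_{n,H_0,V}(f)}\leq2\sum_{j=0}^{n-1}\norm V^j\int|s|^j\,d|\nu_f|(s).
\end{equation}
For $f\in\Wcal_n$, we have $R_{n,H_0,V}(f)=T_{f^{[n]}}^{H_0+V,H_0,\dots,H_0}(V,\dots,V)$.
\end{lemma}

\begin{proof}
For $f\in\Wcal_j$, the $j$th Taylor coefficient of $t\mapsto f(H_0+tV)$ at $0$ exists in the operator norm and equals $T_{f^{[j]}}^{H_0,\dots,H_0}(V,\dots,V)$, with the integral taken strongly \cite{ACDS}. This gives \eqref{eq:crude}. For $f(t)=e^{ist}$, the last claim is Duhamel's formula iterated $n$ times. The general case follows by integration against $\nu_f$.
\end{proof}

\bigskip

{\bf A counterexample.} The following example limits what can be true. It is an adaptation of the example in \cite{Davies}; compare \cite{CLPST,CSZ}.

\begin{example}\label{ex}
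Let $g(t)=\sqrt{1+t^2}$ and $f(t)=t^{n-1}g(t)$, so that $f^{(n)}$ is bounded. By Proposition \ref{prop:dd}\,\eqref{dd:zero}, if $n-1$ of the arguments of $f^{[n]}$ are $0$, then $f^{[n]}$ equals $g^{[1]}$ of the other two. On $\Complex^N$, let $E^\pm$ be the spectral measures of $\pm\operatorname{diag}(b,b^2,\dots,b^N)$. As $b\to\infty$, the matrix $\big(g^{[1]}(b^i,-b^j)\big)$ tends to $J=(\sgn(i-j))$. The matrix $J$ is skew-symmetric, with eigenvectors $(\zeta^j)_j$ and eigenvalues $(\zeta+1)/(\zeta-1)$, where $\zeta^N=-1$. Its singular values are therefore $|\cot\frac{(2k-1)\pi}{2N}|$, $1\leq k\leq N$.

(a) Take $E_0=E^+$ and $E_n=E^-$, and let the other $E_j$ be concentrated at $0$. Let every $V_j$ be the projection onto the constant vectors. Then $T_{f^{[n]}}(V_1,\dots,V_n)\to J/N$. The $k$th singular value of $J/N$ is at least $1/(2\pi k)$ for $k\leq N/4$.

(b) By (a), Schur multiplication by $J$ has norm at least $c\log N$ on the trace class. By duality, the same holds for the operator norm. Fix $j$, take $E_{j-1}=E^+$ and $E_j=E^-$, and let the other spectral measures be concentrated at $0$. For large $b$, a suitable contraction $V_j$ and suitable rank one partial isometries $V_i$, $i\neq j$, then give $\|T_{f^{[n]}}(V_1,\dots,V_n)\|\geq c\log N$.
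\end{example}

\section{Martingale differences}\label{sec:mart}

Let $\Mcal_0\subset\dots\subset\Mcal_N$ be von Neumann subalgebras of $\Mcal$ with trace preserving conditional expectations $\Ecal_k$. Let $\Zcal_k$ be the center of $\Mcal_k$, and put $\delta_k=\Ecal_k-\Ecal_{k-1}$ for $1\leq k\leq N$. On $L_2$, the $\delta_k$ are mutually orthogonal projections. No constant in this section depends on the filtration.

We recall Cuculescu's construction \cite{Cuc}. Let $0\leq A\in L_1$, $A_k=\Ecal_kA$ and $\la>0$. Starting from $q_{-1}=1$, define
\[
e_k=1_{(\la,\infty)}(q_{k-1}A_kq_{k-1}),\qquad q_k=q_{k-1}-e_k,\qquad G_k=q_kA_kq_k
\]
for $0\leq k\leq N$. The $q_k\in\Mcal_k$ are decreasing projections, and
\begin{equation}\label{eq:cuc}
q_{k-1}A_kq_{k-1}=G_k+e_kA_ke_k,\qquad0\leq G_k\leq\la,\qquad e_kA_ke_k\geq\la e_k .
\end{equation}
Consequently,
\begin{equation}\label{eq:cuc2}
\la\,\tau(1-q_N)\leq\sum_k\tau(e_kA)\leq\norm A_1 .
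\end{equation}
We also need the inequality (cf. \cite{Rand})
\begin{equation}\label{eq:good}
\sum_{k=1}^N\norm{\delta_kG_k}_2^2\leq2\la\norm A_1 .
\end{equation}
To check it, put $C_k=\Ecal_{k-1}G_k$. By \eqref{eq:cuc}, $G_{k-1}-C_k=\Ecal_{k-1}(e_kA_ke_k)$. Thus $0\leq C_k\leq G_{k-1}\leq\la$ and $\norm{G_{k-1}}_2^2-\norm{C_k}_2^2\leq2\la\tau(e_kA)$. It follows that
\[
\norm{\delta_kG_k}_2^2=\norm{G_k}_2^2-\norm{C_k}_2^2\leq\norm{G_k}_2^2-\norm{G_{k-1}}_2^2+2\la\tau(e_kA).
\]
Summing over $k$ and using $\norm{G_N}_2^2\leq\la\tau(q_NA)$ gives \eqref{eq:good}.

\begin{prop}\label{prop:linear}
For each $k$, let $S_k$ be a convex combination of maps $X\mapsto aXb$, where $a,b$ are contractions in $\Zcal_{k-1}$. Then $S=\sum_{k=1}^NS_k\delta_k$ satisfies
\[
\norm{SA}_{1,\infty}\leq c\norm A_1,\qquad\norm{SA}_p\leq c_p\norm A_p\quad(1<p<\infty).
\]
\end{prop}

\begin{proof}
The map $S_k$ is a contraction on each $L_p$, commutes with $\delta_k$, and is an $\Mcal_{k-1}$-bimodule map. For the weak type bound, we may assume that $A\geq0$, by \eqref{eq:half}. Fix $t>0$ and take $\la=\norm A_1/t$, so that $\tau(1-q_N)\leq t$. By \eqref{eq:cuc},
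\[
\sum_kq_{k-1}(S_k\delta_kA)q_{k-1}=X+Y,
\]
where $X=\sum_kS_k\delta_kG_k$ and $Y=\sum_kS_k\delta_k(e_kA_ke_k)$. Hence $Z=SA-X-Y$ satisfies $q_NZq_N=0$. Writing $Z=(1-q_N)Z+q_NZ(1-q_N)$, we get $\mu_{2t}(Z)=0$. By orthogonality and \eqref{eq:good}, $\norm X_2^2\leq2\la\norm A_1$. By \eqref{eq:cuc2}, $\norm Y_1\leq2\norm A_1$. Therefore
\[
\mu_{4t}(SA)\leq\mu_t(X)+\mu_t(Y)\leq(\sqrt2+2)\norm A_1/t .
\]

By orthogonality, $S$ is a contraction on $L_2$. The Marcinkiewicz interpolation theorem (see \cite{Dirksen}) gives the bound for $1<p\leq2$. The adjoint of $S$ has the same form, so the bound holds for $p>2$ as well.
\end{proof}

For a sequence $(y_k)_{k=1}^N$ in $L_p$, put
\[
\norm{(y_k)}_{p,u}=\max_{\eps_k=\pm1}\Big\|\sum_k\eps_ky_k\Big\|_p .
\]
If the $\eps'_k$ are independent random signs, then $\sum_k\eps_kx_ky_k=\Ex\big(\sum_k\eps_k'x_k\big)\big(\sum_k\eps_k\eps_k'y_k\big)$. So
\begin{equation}\label{eq:holder}
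\norm{(x_ky_k)}_{r,u}\leq\norm{(x_k)}_{p,u}\norm{(y_k)}_{s,u}\qquad\text{if }\ \tfrac1r=\tfrac1p+\tfrac1s\leq1 .
\end{equation}
By Proposition \ref{prop:linear}, for contractions $a_k,b_k\in\Zcal_{k-1}$,
\begin{equation}\label{eq:uncond}
\norm{(a_k\delta_k(V)b_k)}_{p,u}\leq c_p\norm V_p\qquad(1<p<\infty).
\end{equation}

\begin{lemma}\label{lem:proj}
(i) If $1<r<\infty$, then $\norm{(\delta_ky_k)}_{r,u}\leq c_r\norm{(y_k)}_{r,u}$.\\
(ii) $\big\|\sum_k\delta_ky_k\big\|_{1,\infty}\leq c\norm{(y_k)}_{1,u}$.
\end{lemma}

\begin{proof}
(i) For $W\in L_{r'}$, we have $\tau\big(W\sum_k\eps_k\delta_ky_k\big)=\tau\big(\sum_k\eps_k\delta_k(W)y_k\big)$. Now apply \eqref{eq:holder} and \eqref{eq:uncond}.

(ii) By the Khintchine inequality of Lust-Piquard and Pisier \cite{LPP}, there is a decomposition $y_k=y_k'+y_k''$ with
\[
\Big\|\Big(\sum_k|y_k'|^2\Big)^{1/2}\Big\|_1+\Big\|\Big(\sum_k|y_k''^*|^2\Big)^{1/2}\Big\|_1\leq c\,\Ex\Big\|\sum_k\eps_ky_k\Big\|_1 .
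\]
Taking adjoints where necessary, it suffices to prove that $\|\sum_k\delta_ky_k\|_{1,\infty}\leq c\norm A_1$ for $A=(\sum_ky_k^*y_k)^{1/2}$. The polar decomposition of the column $(y_k)$ gives $y_k=v_kA^{1/2}$ with $\sum_k\norm{v_k}_2^2\leq\norm A_1$. Apply Cuculescu's construction to $A$ with $\la=\norm A_1/t$, and write
\[
\sum_k\delta_ky_k=\sum_k\delta_k(y_k)(1-q_{k-1})+\sum_k\delta_k(y_ke_k)+\sum_k\delta_k(y_kq_k).
\]
The first sum is annihilated on the right by $q_N$, so its $\mu_t$ is $0$. The $L_1$-norm of the second is at most
\[
2\sum_k\norm{v_k}_2\|A^{1/2}e_k\|_2\leq2\norm A_1 .
\]
For the third, let $z\in\Mcal_k\cap L_2$. Then $\|A^{1/2}q_kz\|_2^2=\tau(z^*G_kz)\leq\la\norm z_2^2$, so that $|\tau(y_kq_kz)|\leq\la^{1/2}\norm{v_k}_2\norm z_2$. Thus $\norm{\Ecal_k(y_kq_k)}_2^2\leq\la\norm{v_k}_2^2$. By orthogonality, the squared $L_2$-norm of the third sum is at most $\la\norm A_1$. Altogether, $\mu_{3t}(\sum_k\delta_ky_k)\leq3\norm A_1/t$.
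\end{proof}

\begin{lemma}\label{lem:para}
Let $1<p,s<\infty$ and $1/r=1/p+1/s\leq1$. Let $V\in L_p$ and $z_k=\delta_kz_k\in L_s$. Then $\Ecal_{k-1}(V)z_k=\delta_ky_k$ for a sequence with
\[
\norm{(y_k)}_{r,u}\leq c\norm V_p\norm{(z_k)}_{s,u}.
\]
The same holds for $z_k\Ecal_{k-1}(V)$.
\end{lemma}

\begin{proof}
Take $y_k=Vz_k-\delta_k(V)z_k$. Then $\Ecal_ky_k=\Ecal_{k-1}(V)z_k$, and hence $\Ecal_{k-1}y_k=0$. The estimate follows from H\"older's inequality, \eqref{eq:holder} and \eqref{eq:uncond}. The other case is symmetric.
\end{proof}

Given contractions $a_{0,k},\dots,a_{n,k}\in\Zcal_{k-1}$, put
\begin{equation}\label{eq:Pi}
\begin{split}
\Pi_k={}&a_{0,k}\Ecal_k(V_1)a_{1,k}\cdots\Ecal_k(V_n)a_{n,k}\\
&-a_{0,k}\Ecal_{k-1}(V_1)a_{1,k}\cdots\Ecal_{k-1}(V_n)a_{n,k}.
\end{split}
\end{equation}

\begin{prop}\label{prop:multi}
Let $1\leq p_j<\infty$, $1/r=\sum_{j=1}^n1/p_j\leq1$ and $V_j\in L_{p_j}$. Let $X$ be a convex combination of sums $\sum_k\Pi_k$, taken over different choices of the $a_{j,k}$. Then $\norm X_{1,\infty}\leq c\prod_j\norm{V_j}_{p_j}$ if $r=1$, and $\norm X_r\leq c\prod_j\norm{V_j}_{p_j}$ if $r>1$.
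\end{prop}

\begin{proof}
For $n=1$, this is Proposition \ref{prop:linear}. Let $n\geq2$, so that all $p_j>1$, and normalize $\norm{V_j}_{p_j}=1$. We show that
\begin{equation}\label{eq:split}
X=Z+\sum_k\delta_ky_k,\qquad\norm Z_r+\norm{(y_k)}_{r,u}\leq c .
\end{equation}
The proposition then follows from Lemma \ref{lem:proj}. Property \eqref{eq:split} is preserved by convex combinations, so we may assume that $X=\sum_k\Pi_k$.

Substitute $\Ecal_k=\Ecal_{k-1}+\delta_k$ in \eqref{eq:Pi}. This gives $2^n-1$ terms, each containing at least one $\delta_k$. The coefficients commute with every $\Ecal_{k-1}V_j$, so they can be moved next to the factors $\delta_kV_j$. Each term thus has the form $U_{1,k}\cdots U_{n,k}$. For each $j$, either $U_{j,k}=\Ecal_{k-1}V_j$ for all $k$, or $U_{j,k}=a_k\delta_k(V_j)b_k$ with contractions $a_k,b_k\in\Zcal_{k-1}$. In the second case, call $j$ \emph{marked}.

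A \emph{block} is an interval $I\subset\{1,\dots,n\}$ with exactly one marked index. Put $z_{I,k}=\prod_{j\in I}U_{j,k}$ and $1/r_I=\sum_{j\in I}1/p_j$. Then $z_{I,k}=\delta_kz_{I,k}$. We claim that
\begin{equation}\label{eq:block}
\norm{(z_{I,k})}_{r_I,u}\leq c\qquad\text{if }|I|<n .
\end{equation}
For $|I|=1$, this is \eqref{eq:uncond}. A longer block has an unmarked endpoint, and removing it leaves a block. Since $1<r_I<\infty$, the claim follows by induction from Lemma \ref{lem:para} and Lemma \ref{lem:proj}\,(i).

If a term has at least two marked indices, partition $\{1,\dots,n\}$ into blocks. By \eqref{eq:block} and \eqref{eq:holder}, the sum of this term over $k$ is bounded in $L_r$, and we include it in $Z$. If a term has one marked index, remove an unmarked endpoint of $\{1,\dots,n\}$. By \eqref{eq:block} and Lemma \ref{lem:para}, the term equals $\delta_ky_k$ with $\norm{(y_k)}_{r,u}\leq c$. This proves \eqref{eq:split}.
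\end{proof}

\section{Main results}\label{sec:main}

The results below are proved in sections \ref{sec:general} and \ref{sec:rem}.

\begin{thm}\label{thm:general}
Let $n,d\geq1$, $0<\alpha\leq1$ and $[\phi]_\alpha<\infty$. Let $1\leq p_j<\infty$ and $1/r=\sum_{j=1}^n1/p_j\leq1$. Then the following hold for all finitely supported spectral measures $E_0,\dots,E_n$ and all $V_j\in L_{p_j}$.\\
(i) If $r=1$, then
\[
\norm{T_\phi(V_1,\dots,V_n)}_{1,\infty}\leq c\,[\phi]_\alpha\prod_{j=1}^n\norm{V_j}_{p_j}.
\]
(ii) If $r>1$, the same bound holds for $\norm{T_\phi(V_1,\dots,V_n)}_r$.\\
The constant depends only on $n$, $d$, $\alpha$ and the $p_j$.
\end{thm}

By Lemma \ref{lem:mikhlin}\,(ii), the theorem covers all symbols that satisfy a Mikhlin condition relative to the diagonal. No translation invariance is assumed.

\begin{thm}\label{thm:HMS}
Let $\phi$ satisfy \eqref{eq:HMS}, let $\mathcal N$ be a von Neumann algebra with a normal faithful semi-finite trace, and let $\Mcal=\mathcal N\,\overline\otimes\,\mathcal B(L^2(\Reals^d))$. Then
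\[
\norm{({\rm id}\otimes S_\phi)(A)}_{1,\infty}\leq c_d\norm\phi_{\rm HMS}\norm A_1,\qquad A\in L_1\cap L_2 .
\]
\end{thm}

\begin{thm}\label{thm:dd}
Let $1\leq p_j<\infty$, $\sum_{j=1}^n1/p_j=1$ and $V_j\in L_{p_j}$. For every $f\in C^n(\Reals)$ and all finitely supported spectral measures on $\Reals$,
\begin{equation}\label{eq:ddweak}
\|T_{f^{[n]}}(V_1,\dots,V_n)\|_{1,\infty}\leq c\,\|f^{(n)}\|_\infty\prod_{j=1}^n\norm{V_j}_{p_j}.
\end{equation}
If $f\in\Wcal_n$, the same bound holds for the integral \eqref{eq:moi} with arbitrary self-adjoint $H_0,\dots,H_n$ affiliated with $\Mcal$.
\end{thm}

\begin{remark}
The bound \eqref{eq:ddweak} passes to limits in measure. It therefore applies whenever a multiple operator integral with $f\in C^n(\Reals)$ is defined as such a limit of sums \eqref{eq:sum}.
\end{remark}

\begin{thm}\label{thm:taylor}
Let $H_0=H_0^*$ be affiliated with $\Mcal$ and let $V=V^*\in\Mcal\cap L_n$. Let $f\in C^{n-1}(\Reals)$ have Lipschitz derivative $f^{(n-1)}$. Assume that $H_0$ is bounded or that $f\in\Wcal_{n-1}$. Then
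\[
\norm{R_{n,H_0,V}(f)}_{1,\infty}\leq c_n\,\|f^{(n)}\|_\infty\norm V_n^n .
\]
\end{thm}

\begin{cor}\label{cor:range}
Let $\Mcal=\BH$ with $\dim\mathcal H=\infty$ and the usual trace, and let $1\leq p_j\leq\infty$. Then \eqref{eq:ddweak} holds with a uniform constant if and only if all $p_j$ are finite and $\sum_j1/p_j\geq1$.
\end{cor}

By Example \ref{ex}\,(a), the decay $1/k$ of the singular values in \eqref{eq:ddweak} cannot be improved, even for rank one operators $V_j$. In particular, Theorem \ref{thm:general} has no analogue for $r<1$.

\section{Estimates for general symbols}\label{sec:general}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Normalize $[\phi]_\alpha=1$ and $\norm{V_j}_{p_j}=1$.

{\it Step 1: reductions.} Pass to $\Mcal\otimes M_{n+1}(\Complex)$, with the spectral measure $E=\bigoplus_jE_j$ and the operators $V_j\otimes e_{j-1,j}$, where the $e_{i,j}$ are matrix units. This replaces $T_\phi(V_1,\dots,V_n)$ by its tensor product with $e_{0,n}$. So we may assume that $E_0=\dots=E_n=E$. Let $F$ be the support of $E$.

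The part of \eqref{eq:sum} coming from the diagonal equals $a\,\Ecal(V_1)\cdots\Ecal(V_n)$, where
\[
a=\sum_y\phi(y,\dots,y)E(y),\qquad\Ecal(X)=\sum_yE(y)XE(y).
\]
Its $L_r$-norm is at most $1$.

For the cube $Q=4^k(l/3+[0,1)^d)$, put $\phi_Q(x)=\phi_{k,l}(4^{-k}x-l/3)$. This symbol vanishes on the diagonal and outside $Q^{n+1}$. By \eqref{eq:unity}, $\phi=\sum_Q\phi_Q$ off the diagonal. Only finitely many $\phi_Q$ are nonzero on $F^{n+1}$.

Split the cubes into $3^d$ classes according to $l$ modulo $3$. It suffices to treat one class. Its cubes of side $4^k$ form a partition $\Dcal_k$ of $\Reals^d$. Since $4l\equiv l\pmod3$, the partition $\Dcal_k$ refines $\Dcal_{k+1}$. Let $\mathcal Q$ be the finite set of cubes of this class for which $\phi_Q$ is nonzero on $F^{n+1}$.

{\it Step 2: approximation by step functions.} Let $\sigma_k$ send each point to the center of the cube of $\Dcal_k$ that contains it. For $Q\in\mathcal Q\cap\Dcal_k$ and $m\geq1$, put
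\[
\psi_{Q,m}=\phi_Q^{\sigma_{k-m}}-\phi_Q^{\sigma_{k-m+1}} .
\]
We have $\phi_Q^{\sigma_k}=0$, since $Q$ contains only one center of $\Dcal_k$ and $\phi_Q$ vanishes on the diagonal. After rescaling, the definition of $[\phi]_\alpha$ gives $\|\phi_Q-\phi_Q^{\sigma_{k-m}}\|_\pi\leq c\,4^{-m\alpha}$ for $m\geq0$. Hence
\[
\phi_Q=\sum_{m\geq1}\psi_{Q,m},\qquad\norm{\psi_{Q,m}}_\pi\leq\kappa_m:=c\,4^{-m\alpha},
\]
and the series converges uniformly. The symbol $\psi_{Q,m}$ has three further properties:
\begin{itemize}
\item[(a)] it vanishes outside $Q^{n+1}$;
\item[(b)] it is constant on products of cubes of $\Dcal_{k-m}$;
\item[(c)] it vanishes when $x_0,\dots,x_n$ lie in a single cube of $\Dcal_{k-m}$.
\end{itemize}

Apply the definition of $\norm\cdot_\pi$ on the finite set $\sigma_{k-m}(F)$, compose the factors with $\sigma_{k-m}$, and multiply them by $1_Q$. By (a) and (b), we obtain
\begin{equation}\label{eq:random}
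\psi_{Q,m}(x)=\kappa_m\,\Ex\prod_{j=0}^na_{j,Q}(x_j),\qquad x\in F^{n+1}.
\end{equation}
Here the $a_{j,Q}$ are random functions on $F$ that are bounded by $1$, vanish outside $Q$, and are constant on the cubes of $\Dcal_{k-m}$. For fixed $m$, we realize them all on one finite probability space.

{\it Step 3: separation of scales.} Fix $m\geq1$ and $0\leq\nu<m$, and put
\[
\Psi_{m,\nu}=\sum_{k\equiv\nu\ ({\rm mod}\ m)}\ \sum_{Q\in\mathcal Q\cap\Dcal_k}\psi_{Q,m}.
\]
Choose $k_0$ and $N$ so that every level $k$ occurring here is one of $k_i=k_0+im$, $1\leq i\leq N$. For $0\leq i\leq N$, let $\Mcal_i$ consist of the elements of $\Mcal$ that commute with $E(Q)$ for all $Q\in\Dcal_{k_i}$. These algebras increase with $i$, and
\[
\Ecal_i(X)=\sum_{Q\in\Dcal_{k_i}}E(Q)XE(Q).
\]
For $1\leq i\leq N$, define
\[
a_{j,i}=\sum_{Q\in\mathcal Q\cap\Dcal_{k_i}}\ \sum_{y\in F}a_{j,Q}(y)E(y).
\]
This is a contraction. It is a linear combination of the projections $E(Q')$ with $Q'\in\Dcal_{k_i-m}=\Dcal_{k_{i-1}}$, so it belongs to $\Zcal_{i-1}$. By \eqref{eq:random},
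\[
\sum_{Q\in\mathcal Q\cap\Dcal_{k_i}}T_{\psi_{Q,m}}(V_1,\dots,V_n)=\kappa_m\,\Ex\big[a_{0,i}\Ecal_i(V_1)a_{1,i}\cdots\Ecal_i(V_n)a_{n,i}\big].
\]
Replacing every $V_j$ by $\Ecal_{i-1}V_j$ restricts the sum \eqref{eq:sum} to points $x_0,\dots,x_n$ in a single cube of $\Dcal_{k_{i-1}}$. By (c), the result is $0$. In the notation of \eqref{eq:Pi}, we conclude that
\[
T_{\Psi_{m,\nu}}(V_1,\dots,V_n)=\kappa_m\,\Ex\sum_{i=1}^N\Pi_i .
\]
By Proposition \ref{prop:multi}, this operator is bounded by $c\kappa_m$, in $\norm\cdot_{1,\infty}$ if $r=1$ and in $\norm\cdot_r$ if $r>1$.

{\it Step 4: summation.} We have $\sum_{Q\in\mathcal Q}\phi_Q=\sum_{m\geq1}\sum_{\nu=0}^{m-1}\Psi_{m,\nu}$. Since $F$ is finite, the corresponding series of operators converges in $L_r$. Part (ii) follows because $\sum_mm\kappa_m<\infty$. Part (i) follows from \eqref{eq:half} because $\sum_mm\kappa_m^{1/2}<\infty$.
\end{proof}

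\begin{proof}[Proof of Theorem \ref{thm:HMS}]
Set $\phi=0$ on the diagonal. By Lemma \ref{lem:mikhlin}\,(i), $[\phi]_{1/4}\leq c\norm\phi_{\rm HMS}$. Choose Borel maps $\sigma_N:\Reals^d\to\Reals^d$ with finitely many values and $\sigma_N(y)\to y$. Let $E^{(N)}(y)$ be multiplication by the indicator of $\sigma_N^{-1}(y)$. Then ${\rm id}\otimes S_{\phi^{\sigma_N}}$ is the map $T_\phi$ formed with $E_0=E_1=1\otimes E^{(N)}$, so Theorem \ref{thm:general} applies to it.

The symbols $\phi^{\sigma_N}$ converge to $\phi$ boundedly off the diagonal, which is a null set. Since $L_2(\Mcal)$ is identified with $L^2(\Reals^{2d};L_2(\mathcal N))$, the operators $({\rm id}\otimes S_{\phi^{\sigma_N}})(A)$ converge to $({\rm id}\otimes S_\phi)(A)$ in $L_2$. The claim follows by lower semicontinuity.
\end{proof}

\begin{remark}
By Lemma \ref{lem:mikhlin}\,(i), the same proof works for a bounded symbol, continuous off the diagonal, whose pieces $\phi_{k,l}$ are uniformly bounded in $H^s$ in each variable separately, for some $s>d/2$.
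\end{remark}

\section{Estimates for divided differences and remainders}\label{sec:rem}

\begin{proof}[Proof of Theorem \ref{thm:dd}]
The estimate \eqref{eq:ddweak} follows from Theorem \ref{thm:general}\,(i) and Lemma \ref{lem:spline}. It extends to the integral \eqref{eq:moi} by Lemma \ref{lem:approx} and lower semicontinuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:taylor}]
{\it Step 1.} For $f\in\Wcal_n$, combine Lemma \ref{lem:rem} with Theorem \ref{thm:dd}, taking $p_1=\dots=p_n=n$.

{\it Step 2.} Let $f\in\Wcal_{n-1}$, and define $f_\eps$ by $d\nu_{f_\eps}(s)=e^{-\eps s^2}d\nu_f(s)$. Then $f_\eps\in\Wcal_n$. Since $f_\eps$ is the convolution of $f$ with a probability density, $\|f_\eps^{(n)}\|_\infty\leq\|f^{(n)}\|_\infty$. By \eqref{eq:crude} and dominated convergence, $R_{n,H_0,V}(f_\eps)\to R_{n,H_0,V}(f)$ in the operator norm. So the bound of Step 1 passes to $f$.

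{\it Step 3.} Let $H_0$ be bounded. Take $\zeta\in C_c^\infty(\Reals)$ equal to $1$ on $[-1,1]$, and put $g_b(t)=\zeta(t/b)f(t)$. The function $g_b$ lies in the Sobolev space $H^n(\Reals)\subset\Wcal_{n-1}$. For large $b$, it has the same remainder as $f$. For $j<n$,
\[
|f^{(j)}(t)|\leq\|f^{(n)}\|_\infty|t|^{n-j}+O(|t|^{n-j-1})\qquad(|t|\to\infty).
\]
The Leibniz rule therefore gives $\limsup_{b\to\infty}\|g_b^{(n)}\|_\infty\leq c_n\|f^{(n)}\|_\infty$. It remains to apply Step 2 to $g_b$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:range}]
Suppose that all $p_j$ are finite and $\beta=\sum_j1/p_j\geq1$. Apply Theorem \ref{thm:dd} with the exponents $\beta p_j$, and use $\norm{V_j}_{\beta p_j}\leq\norm{V_j}_{p_j}$. Conversely, Example \ref{ex}\,(b) excludes $p_j=\infty$, since $\norm X\leq\norm X_{1,\infty}$ in $\BH$. Taking $f(t)=t^n$ and all $V_j$ equal to one projection of rank $N$ gives $N\leq cN^\beta$ for every $N$. Hence $\beta\geq1$.
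\end{proof}

\begin{remark}
Let $n\geq2$, $r=1$ and $E_0=\dots=E_n$. The terms $\delta_ky_k$ in \eqref{eq:split} have trace zero, so the proof of Theorem \ref{thm:general} also bounds $|\tau[T_\phi(V_1,\dots,V_n)]|$. Together with Lemmas \ref{lem:spline} and \ref{lem:approx} and the integral form of the Taylor remainder, this gives another proof of the estimate \eqref{eq:trace} of \cite{PSS}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ACDS} N.A. Azamov, A.L. Carey, P.G. Dodds, F.A. Sukochev, Operator integrals, spectral shift, and spectral flow, \emph{Canad. J. Math.} {\bf 61} (2009), 241--263.

\bibitem{CCP} L. Cadilhac, J.M. Conde-Alonso, J. Parcet, Spectral multipliers in group algebras and noncommutative Calder\'on--Zygmund theory, \emph{J. Math. Pures Appl.} {\bf 163} (2022), 450--472.

\bibitem{CPSZ} M. Caspers, D. Potapov, F. Sukochev, D. Zanin, Weak type commutator and Lipschitz estimates: resolution of the Nazarov--Peller conjecture, \emph{Amer. J. Math.} {\bf 141} (2019), 593--610.

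\bibitem{CR1} M. Caspers, J. Reimann, On the best constants of Schur multipliers of second order divided difference functions, \emph{Math. Ann.} (2025).

\bibitem{CR2} M. Caspers, J. Reimann, On the best constants of Schur multipliers of higher order divided difference functions, preprint, 2025.

\bibitem{CSZ} M. Caspers, F. Sukochev, D. Zanin, Weak $(1,1)$ estimates for multiple operator integrals and generalized absolute value functions, \emph{Israel J. Math.} {\bf 244} (2021), 245--271.

\bibitem{CLPST} C. Coine, C. Le Merdy, D. Potapov, F. Sukochev, A. Tomskova, Resolution of Peller's problem concerning Koplienko--Neidhardt trace formulae, \emph{Proc. London Math. Soc.} {\bf 113} (2016), 113--139.

\bibitem{CGPT} J.M. Conde-Alonso, A.M. Gonz\'alez-P\'erez, J. Parcet, E. Tablate, Schur multipliers in Schatten--von Neumann classes, \emph{Ann. of Math.} {\bf 198} (2023), 1229--1260.

\bibitem{Cuc} I. Cuculescu, Martingales on von Neumann algebras, \emph{J. Multivariate Anal.} {\bf 1} (1971), 17--27.

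\bibitem{Davies} E.B. Davies, Lipschitz continuity of functions of operators in the Schatten classes, \emph{J. London Math. Soc.} {\bf 37} (1988), 148--157.

\bibitem{DL} R.A. DeVore, G.G. Lorentz, Constructive Approximation, Springer-Verlag, Berlin, 1993.

\bibitem{DLMV} F. Di Plinio, K. Li, H. Martikainen, E. Vuorinen, Multilinear singular integrals on non-commutative $L^p$ spaces, \emph{Math. Ann.} {\bf 378} (2020), 1371--1414.

\bibitem{Dirksen} S. Dirksen, Noncommutative Boyd interpolation theorems, \emph{Trans. Amer. Math. Soc.} {\bf 367} (2015), 4079--4110.

\bibitem{DS} K. Dykema, A. Skripka, Higher order spectral shift, \emph{J. Funct. Anal.} {\bf 257} (2009), 1092--1132.

\bibitem{FK} T. Fack, H. Kosaki, Generalized $s$-numbers of $\tau$-measurable operators, \emph{Pacific J. Math.} {\bf 123} (1986), 269--300.

\bibitem{GPPR} A.M. Gonz\'alez-P\'erez, J. Parcet, J. P\'erez Garc\'ia, \'E. Ricard, Riesz--Schur transforms, preprint, 2024.

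\bibitem{Hyt} T. Hyt\"onen, The sharp weighted bound for general Calder\'on--Zygmund operators, \emph{Ann. of Math.} {\bf 175} (2012), 1473--1506.

\bibitem{LPP} F. Lust-Piquard, G. Pisier, Non commutative Khintchine and Paley inequalities, \emph{Ark. Mat.} {\bf 29} (1991), 241--260.

\bibitem{NP} F. Nazarov, V. Peller, Lipschitz functions of perturbed operators, \emph{C. R. Math. Acad. Sci. Paris} {\bf 347} (2009), 857--862.

\bibitem{Parcet} J. Parcet, Pseudo-localization of singular integrals and noncommutative Calder\'on--Zygmund theory, \emph{J. Funct. Anal.} {\bf 256} (2009), 509--593.

\bibitem{PR} J. Parcet, N. Randrianantoanina, Gundy's decomposition for non-commutative martingales and applications, \emph{Proc. London Math. Soc.} {\bf 93} (2006), 227--252.

\bibitem{Pisier} G. Pisier, Grothendieck's theorem, past and present, \emph{Bull. Amer. Math. Soc.} {\bf 49} (2012), 237--323.

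\bibitem{PSS} D. Potapov, A. Skripka, F. Sukochev, Spectral shift function of higher order, \emph{Invent. Math.} {\bf 193} (2013), 501--538.

\bibitem{PS} D. Potapov, F. Sukochev, Operator-Lipschitz functions in Schatten--von Neumann classes, \emph{Acta Math.} {\bf 207} (2011), 375--389.

\bibitem{Rand} N. Randrianantoanina, Non-commutative martingale transforms, \emph{J. Funct. Anal.} {\bf 194} (2002), 181--212.

\end{thebibliography}

\end{document}
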